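\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem*{Remark*}{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Event}{\mathcal{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\neigh}{\mathcal{N}}
\newcommand{\cneigh}{\mathcal{CN}}

\title{The optimal exponent in the density theorem for the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tikhomirov proved that the hypercube $Q_n$ is contained in every bipartite graph of density
$1/2$ whose parts have $2^{2n-cn}$ vertices, where $c=0.03656$.
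We show that parts of size $2^{n+o(n)}$ suffice, which is best possible up to the $o(n)$ term.
More generally, at any fixed density $p\leq 1/2$ it suffices that one part has $p^{-n-o(n)}$
vertices and the other $2^{n+o(n)}$. In particular, the $k$--color Ramsey number of $Q_n$
is at most $k^{n+o(n)}$.
\end{abstract}

\maketitle

\section{Introduction}

For a graph $H$, let $r_k(H)$ be the least $N$ such that, however the edges of $K_N$ are given
$k$ colors, some color class contains $H$; we write $r(H)=r_2(H)$.
The hypercube $Q_n$ is the graph on $\{-1,1\}^n$ in which two vectors are adjacent if they differ
in one coordinate. Burr and Erd\H os \cite{BE} asked whether $r(Q_n)=O(2^n)$.
Successive upper bounds are due to Beck \cite{Beck}, Graham, R\"odl and Ruci\'nski \cite{GRR},
Shi \cite{Shi1,Shi2}, Fox and Sudakov \cite{FS1}, Conlon, Fox and Sudakov \cite{CFS},
Lee \cite{Lee}, and Tikhomirov \cite{T}. The strongest of these come from {\it density theorems},
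which find the cube in any large dense bipartite graph, and are applied to the most popular color.
The following one is valid for all bipartite graphs of bounded degree.

\begin{theorem*}[{\cite[Theorem~4.7]{CFS}}]
A bipartite graph with $m$ vertices and maximum degree $\Delta\geq 2$ embeds into each bipartite graph
of density $p$ whose parts have size at least $16\Delta^{1/\Delta}p^{-\Delta}m$.
\end{theorem*}

For the cube this requires parts of size $O((2/p)^n)$, which is $O(2^{2n})$ at $p=1/2$.
Tikhomirov used the structure of $Q_n$ to bring the exponent below $2$.

\begin{theorem*}[{\cite[Theorem~1.1]{T}}]
Let $c=0.03656$ and let $n$ be large. Then $Q_n$ embeds into each bipartite graph of density at least
$1/2$ whose parts have size at least $2^{2n-cn}$.
\end{theorem*}

A recent preprint of OpenAI \cite{OAI} proves that $r(Q_n)=O(2^n)$.
That result is not a density theorem. As its introduction explains, the proof derives discrepancy estimates
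from the absence of a cube in {\it both} colors. To our knowledge, the exponent $2-c$
has remained the best one for a single graph of density $1/2$.
Here we replace it with $1+o(1)$.

\begin{theorem}\label{thmain}
There is a universal constant $n_0$ with the following property.
Let $n\geq n_0$ and $p\in(0,1/2]$, and put $\ell:=(n\log n)^{2/3}$.
If a bipartite graph $G=(V^{up}_G,V^{down}_G,E_G)$ has density at least $p$ and
$$
|V^{up}_G|\geq p^{-n-20\ell},\qquad |V^{down}_G|\geq 2^n\,p^{-20\ell},
$$
then $G$ contains $Q_n$. In particular, $Q_n$ is contained in every bipartite graph of density
at least $1/2$ with at least $2^{n+20(n\log n)^{2/3}}$ vertices in each part.
\end{theorem}

\begin{Remark*}
Each part must have at least $2^{n-1}$ vertices, so the exponent is optimal at density $1/2$,
and hence at every larger density.
We do not obtain the bound $O(2^n)$ at density $1/2$; see Remark~\ref{r:open}.
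\end{Remark*}

In a $k$--coloring of a complete bipartite graph some color has density at least $1/k$. This gives

\begin{cor}\label{cor}
Let $n\geq n_0$, $k\geq 2$ and $N:=\lceil k^{n+20(n\log n)^{2/3}}\rceil$.
Every $k$--coloring of the edges of $K_{N,N}$ contains a monochromatic $Q_n$.
Consequently, $r_k(Q_n)\leq 2N$.
\end{cor}

For $k=2$ the corollary is weaker than the result of \cite{OAI}.
For fixed $k\geq 3$ it improves the bound $O((2k)^n)$ given by \cite{CFS} to $k^{n+o(n)}$.

\medskip

Let us describe the proof. The classical dependent random choice \cite{FS1,FS2} maps one side of the cube
uniformly into a prepared set of vertices, and then looks for the other side in common neighborhoods of $n$--tuples.
It is shown in \cite{T} that these neighborhoods may all lie in one small set.
We avoid this obstacle by letting the images of the first side be correlated, but only over short distances.
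\begin{itemize}
\item[\bf(I)] We split the upper side of $Q_n$ into {\it cells} of size $e^{o(n)}$ in such a way that
the $n$ neighbors of each lower vertex lie in only $o(n)$ cells.
The cells are subsets of Hamming spheres of radius about $n^{1/3}$.
\item[\bf(II)] Each cell receives an independent random {\it seed} in $V^{up}_G$.
A lower vertex is mapped to a random common neighbor of the seeds of the cells next to it.
Its image obeys only $o(n)$ constraints, and so is spread over a $p^{o(n)}$ fraction of $V^{down}_G$.
\item[\bf(III)] An upper vertex is mapped to a fresh sample of its own seed, drawn from the conditional
distribution given the images of its $n$ neighbors and the other seeds they use.
\end{itemize}
The result is always a homomorphism. The sample in {\bf(III)} has the same distribution as a seed, and distant
samples are independent, so distant vertices rarely collide, however the common neighborhoods overlap.
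A vertex has only $e^{o(n)}$ nearby vertices. To separate it from these, it is enough that
the conditional distribution in {\bf(III)} is spread over $e^{o(n)}$ points.
This holds because each of the $n$ neighbors multiplies the likelihood of a seed by at most about $1/p$.
The local lemma then removes all collisions.

Several ingredients have precedents. Seeds that act on a portion of the embedded graph are used by
Lee \cite{Lee} and by Altschuler, Huang and Tikhomirov \cite{AHT}.
The local lemma is used to avoid collisions in \cite{CFS}.
Randomly chosen centers and conditional distributions of hidden seeds both appear in \cite{OAI},
and the likelihood comparison in Lemma~\ref{l:resample} is a simple case of the
``gated posterior comparison'' of that paper.
What allows us to work with a single color is the combination of the partition in {\bf(I)}
with a version of dependent random choice that controls {\it ratios} of sizes of common neighborhoods.
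Apart from the local lemma, the proof of Theorem~\ref{thmain} is self-contained.

\medskip

The paper is organized as follows. Section~\ref{s:not} fixes notation and states the local lemma.
Section~\ref{s:drc} contains the dependent random choice, and Section~\ref{s:cells} constructs the cells.
In Section~\ref{s:emb} we carry out steps {\bf(II)--(III)} for an arbitrary bipartite graph with such cells.
Section~\ref{s:main} completes the proof and discusses what remains open.

\section{Notation and preliminaries}\label{s:not}

Logarithms are natural unless a base is shown. Following \cite{T}, we write a bipartite graph as
$G=(V^{up}_G,V^{down}_G,E_G)$ and speak of its upper and lower vertices.
Its density is $|E_G|/(|V^{up}_G|\,|V^{down}_G|)$.
We write $\neigh_G(v)$ for the neighborhood of $v$, and $\cneigh_G(\mathbf x)$ for the set of common
neighbors of the entries of a tuple $\mathbf x$. Tuples are ordered and may have repeated entries.
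For the empty tuple of upper vertices, $\cneigh_G(\mathbf x)=V^{down}_G$.
The upper vertices of $Q_n$ are the vectors with an even number of coordinates equal to $-1$,
and distances in $Q_n$ are Hamming distances.

We use the Lov\'asz local lemma in the following form.

\begin{lemma}\label{l:lll}
Consider a finite family of independent random variables and a finite family of events.
Suppose that each event is determined by a specified non-empty set of at most $k$ of the variables, its scope.
Suppose also that, for each variable, the probabilities of the events having it in their scope
sum to at most $1/(4k)$. Then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Call the events $\Event_i$, and write $j\sim i$ if $j\neq i$ and the two scopes meet.
By the general local lemma \cite[Chapter~5]{AS}, it suffices to find $x_i\in[0,1)$ with
$\Prob(\Event_i)\leq x_i\prod_{j\sim i}(1-x_j)$ for all $i$.
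Take $x_i:=2\Prob(\Event_i)\leq 1/2$. Then $\sum_{j\sim i}x_j\leq 1/2$, so the product is at least $1/2$.
\end{proof}

\section{The dependent random choice}\label{s:drc}

We need tuples whose common neighborhood is large and does not grow much when one entry is deleted.

\begin{defi}
Let $G'$ be a bipartite graph and $q\in(0,1]$. For a $d$--tuple $\mathbf x$ of upper vertices,
let $\mathbf x^{(i)}$ be obtained by deleting its $i$-th entry.
We call $\mathbf x$ {\bf $q$--stable} if
$$
|\cneigh_{G'}(\mathbf x)|\geq q^d\,|V^{down}_{G'}|\qquad\mbox{and}\qquad
|\cneigh_{G'}(\mathbf x)|\geq q\,|\cneigh_{G'}(\mathbf x^{(i)})|\quad\mbox{for all }1\leq i\leq d.
$$
\end{defi}

Stability does not depend on the order of the entries.
The next lemma is a variant of the first moment argument of \cite{FS1}.

\begin{lemma}[A set with mostly stable tuples]\label{l:drc}
Let $\alpha\in(0,1]$, $\eta>0$, $d,t\in\N$ and $q:=\alpha e^{-\eta}$.
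Let $G'$ be a bipartite graph with non-empty parts in which every lower vertex has at least
$\alpha|V^{up}_{G'}|$ neighbors. Then there is a set $A\subset V^{up}_{G'}$ such that
\begin{itemize}
\item $|A|\geq\frac12\alpha^t\,|V^{up}_{G'}|$;
\item some lower vertex is adjacent to all of $A$;
\item at most $4d\,e^{-\eta t}\,|A|^d$ tuples in $A^d$ are not $q$--stable.
\end{itemize}
\end{lemma}
\begin{proof}
Write $U:=V^{up}_{G'}$. For a tuple $\mathbf x$ of elements of $U$ put
$\varphi(\mathbf x):=|\cneigh_{G'}(\mathbf x)|/|V^{down}_{G'}|$, and let
$$
S_j:=\sum_{\mathbf x\in U^j}\varphi(\mathbf x)^t,\qquad j\geq 0,
$$
so that $S_0=1$. By the degree assumption, the average of $\varphi(\mathbf x,z)$ over $z\in U$ is
at least $\alpha\varphi(\mathbf x)$. Jensen's inequality therefore gives
\begin{equation}\label{e:S}
S_j\geq \alpha^t|U|\,S_{j-1}\quad(j\geq 1),\qquad\mbox{and hence}\qquad S_d\geq(\alpha^t|U|)^d.
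\end{equation}

Let $A$ be the common neighborhood of $t$ independent uniformly random lower vertices.
The second assertion then always holds.
A tuple $\mathbf x\in U^d$ belongs to $A^d$ with probability $\varphi(\mathbf x)^t$, so $\Exp\,|A|^d=S_d$.
By \eqref{e:S}, for each $i$ the expected number of $\mathbf x\in A^d$ with
$\varphi(\mathbf x)<q\,\varphi(\mathbf x^{(i)})$ is at most
$$
q^t\,|U|\,S_{d-1}\leq e^{-\eta t}S_d,
$$
and the expected number with $\varphi(\mathbf x)<q^d$ is at most
$q^{dt}|U|^d\leq e^{-\eta t}S_d$.
Thus the number $B$ of tuples in $A^d$ that are not $q$--stable satisfies
$\Exp\,B\leq(d+1)e^{-\eta t}S_d\leq\delta S_d/2$, where $\delta:=4d\,e^{-\eta t}$.
Some realization of $A$ therefore has
$$
|A|^d-B/\delta\geq S_d/2.
$$
For this realization $B\leq\delta|A|^d$, and $|A|\geq(S_d/2)^{1/d}\geq\frac12\alpha^t|U|$.
\end{proof}

\section{Partitioning the hypercube into cells}\label{s:cells}

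The following notion captures the only property of the cube that we use, beyond its size and degree.

\begin{defi}
Let $H$ be a bipartite graph and $d,M\in\N$. A partition of $V^{up}_H$ into non-empty sets, called
{\bf cells}, is a {\bf $(d,M)$--partition} if each cell has at most $M$ elements and,
for each $v\in V^{down}_H$, at most $d$ cells meet $\neigh_H(v)$.
\end{defi}

Subcubes are poor cells: with subcubes of dimension $j$ in fixed directions,
a neighborhood meets $n-j+1$ cells. Spheres do much better, because a sphere of radius $r$ whose center is at
distance $r+1$ from $v$ contains $r+1$ neighbors of $v$.

\begin{lemma}[Existence of cells]\label{l:cells}
Let $n\geq 16$ and let $r$ be an integer with $1\leq r\leq\sqrt n/4$.
Then $Q_n$ has a $(d,M)$--partition with
$$
d=\Big\lfloor\frac{13\,n\log n}{r}\Big\rfloor,\qquad M=n^r.
$$
\end{lemma}
\begin{proof}
Let $\Sigma(u)$ be the set of vertices at distance exactly $r$ from $u$, and let $s:=\binom nr$ be its size.
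Declare each vertex of $Q_n$ a {\it center} independently with probability $\theta:=4\log n/s<1$.
An upper vertex $u$ is {\it covered} if $\Sigma(u)$ contains a center, and in that case we assign $u$ to one such center.
The vertices assigned to the same center form a cell, and each uncovered upper vertex forms a cell by itself.
Every cell has at most $s\leq n^r$ elements.

Fix a lower vertex $v$. The number of cells meeting its neighborhood is at most $N_1(v)+N_2(v)$,
where $N_1(v)$ counts the centers at distance $r-1$ or $r+1$ from $v$, and $N_2(v)$ counts the uncovered
neighbors of $v$. The variable $N_1(v)$ is binomial, with mean
$$
\theta\bigg(\binom n{r+1}+\binom n{r-1}\bigg)
=4\log n\,\Big(\frac{n-r}{r+1}+\frac{r}{n-r+1}\Big)\leq\frac{4n\log n}{r}=:\mu.
$$
Since $\Exp\,e^{N_1(v)}\leq e^{(e-1)\mu}$, Markov's inequality gives
$$
\Prob\{N_1(v)\geq 3\mu\}\leq e^{-\mu}=n^{-4n/r}.
$$

Next, put $f:=\lfloor n/(2r)\rfloor$. Distinct neighbors $u,u'$ of $v$ are at distance $2$, so
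$$
|\Sigma(u)\cap\Sigma(u')|=2\binom{n-2}{r-1}=\frac{2r(n-r)}{n(n-1)}\,s\leq\frac{2r}{n}\,s.
$$
Hence, for any set $F$ of $f$ neighbors of $v$,
$$
\Big|\bigcup_{u\in F}\Sigma(u)\Big|\geq fs-\binom f2\frac{2r}{n}\,s\geq\frac{fs}{2}.
$$
The probability that no vertex of $F$ is covered is thus at most $e^{-\theta fs/2}=n^{-2f}$.
A union bound over $F$ yields $\Prob\{N_2(v)\geq f\}\leq n^{-f}$.

Let $\Event_v$ be the event that $N_1(v)\geq 3\mu$ or $N_2(v)\geq f$. We have shown that
$\Prob(\Event_v)\leq 2n^{-f}$. This event is determined by the choices made at the vertices at distance $r\pm1$
from $v$. There are at most $k:=2n^{r+1}$ of them, and each choice is in the scope of at most $k$ events.
The assumption $n\geq 16r^2$ gives $f\geq 8r\geq 2r+6$, so
$$
k\cdot 2n^{-f}\leq\frac1{4k}.
$$
By Lemma~\ref{l:lll}, there is a choice of centers for which no $\Event_v$ occurs.
Then every neighborhood meets at most $3\mu+f\leq 13n\log n/r$ cells.
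\end{proof}

\section{Embedding by resampling the seeds}\label{s:emb}

In this section we prove the following embedding statement. Its point is that the number $m$ of vertices
and the factor $q^{-\Delta}$ enter through their maximum, whereas in the theorem of \cite{CFS}
they enter through their product.

\begin{prop}\label{p:emb}
Let $H$ be a bipartite graph without isolated vertices, with maximum degree at most $\Delta$ and at most $m$
vertices in each part. Assume that $H$ has a $(d,M)$--partition, and put
\begin{equation}\label{e:D}
K:=3dM\Delta^2,\qquad D:=K^{16}.
\end{equation}
Let $G'$ be a bipartite graph, $q\in(0,1]$ and $A\subset V^{up}_{G'}$.
Suppose that some lower vertex is adjacent to all of $A$, that at most $|A|^d/D$ tuples in $A^d$
are not $q$--stable, and that
\begin{equation}\label{e:sizes}
|A|\geq D\max(m,q^{-\Delta}),\qquad |V^{down}_{G'}|\geq D\,m\,q^{-d}.
\end{equation}
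Then $G'$ contains $H$.
\end{prop}

We first construct a random homomorphism, then bound its collision probabilities,
and finally apply the local lemma. The assumptions of the proposition are in force throughout the section.

\medskip

{\bf The random homomorphism.}
For each $v\in V^{down}_H$, let $J_v$ be a set of exactly $d$ indices, consisting of the cells that meet
$\neigh_H(v)$ and, if necessary, some extra indices used by $v$ alone.
Take the following mutually independent random variables:
\begin{itemize}
\item a {\it seed} $X_s$, uniform on $A$, for each index $s\in\bigcup_vJ_v$;
\item a variable $\xi_w$, uniform on $[0,1]$, for each vertex $w$ of $H$.
\end{itemize}
For a set of indices $J$ we write $X_J:=(X_s)_{s\in J}$.

For $v\in V^{down}_H$, the set $\cneigh_{G'}(X_{J_v})$ is non-empty by our assumption on $A$.
We use $\xi_v$ to select a uniformly random element $Y_v$ of it.

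Now let $u\in V^{up}_H$, and let $c$ be the cell containing $u$. Note that $c\in J_v$ for all $v\in\neigh_H(u)$.
Put
$$
I_u:=\bigcup_{v\in\neigh_H(u)}J_v\setminus\{c\},\qquad
\omega_u:=\big(X_{I_u},\,(Y_v)_{v\in\neigh_H(u)}\big),
$$
and let $\nu_u$ be the conditional distribution of $X_c$ given $\omega_u$.
Thus $\nu_u$ is a probability measure on $A$ which is a function of $\omega_u$.
We use $\xi_u$ to select an element $Z_u$ of the support of $\nu_u$, with distribution $\nu_u$.
Since $\xi_u$ is independent of $\omega_u$,
\begin{equation}\label{e:same}
(Z_u,\omega_u)\ \mbox{ has the same distribution as }\ (X_c,\omega_u).
\end{equation}
In particular, $Z_u$ is uniform on $A$. The seed $X_c$ is always adjacent to $Y_v$ for all $v\in\neigh_H(u)$,
so the same is true of every point in the support of $\nu_u$.
Hence $u\mapsto Z_u$, $v\mapsto Y_v$ is a homomorphism from $H$ to $G'$.

\begin{lemma}[Collisions of upper vertices]\label{l:resample}
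For any two distinct vertices $u,u'\in V^{up}_H$,
$$
\Prob\{Z_u=Z_{u'}\}\leq\frac{\Delta}{D}+\frac{2}{\sqrt D}.
$$
\end{lemma}
\begin{proof}
Let $c$ be the cell of $u$ and put $\theta:=D^{-1/2}$. We first show that
\begin{equation}\label{e:atom}
\Prob\{\nu_u(X_c)>\theta\}\leq\Delta/D+\theta.
\end{equation}
Consider a value $x_c\in A$ of $X_c$ and a value $\omega=(x_{I_u},(y_v)_{v\in\neigh_H(u)})$ of $\omega_u$.
Their joint probability is
$$
P(x_c,\omega)=|A|^{-|I_u|-1}\prod_{v\in\neigh_H(u)}
\frac{\mathbf 1\{y_v\in\cneigh_{G'}(x_{J_v})\}}{|\cneigh_{G'}(x_{J_v})|}.
$$
Let $P(\omega):=\sum_{x_c}P(x_c,\omega)$, so that $\nu_u(x_c)=P(x_c,\omega)/P(\omega)$ when $\omega_u=\omega$.
We compare $P$ with the experiment in which the neighbors of $u$ ignore the seed of $c$, that is, with
$$
R(\omega):=|A|^{-|I_u|}\prod_{v\in\neigh_H(u)}
\frac{\mathbf 1\{y_v\in\cneigh_{G'}(x_{J_v\setminus\{c\}})\}}{|\cneigh_{G'}(x_{J_v\setminus\{c\}})|}.
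$$
This is a probability mass function in $\omega$. Consequently,
$$
\Prob\{P(\omega_u)<\theta R(\omega_u)\}\leq\sum_\omega\theta R(\omega)=\theta.
$$
Each $X_{J_v}$ is uniform on $A^d$. So, with probability at least $1-\Delta/D-\theta$,
we have $P(\omega_u)\geq\theta R(\omega_u)$ and all the tuples $X_{J_v}$, $v\in\neigh_H(u)$, are $q$--stable.
On this event, stability bounds each factor in the product defining $P(X_c,\omega_u)$ by $1/q$ times the
corresponding factor of $R(\omega_u)$. Using \eqref{e:sizes}, we obtain
$$
P(X_c,\omega_u)\leq\frac{q^{-\Delta}}{|A|}\,R(\omega_u)\leq\frac{R(\omega_u)}{D}
\leq\frac{P(\omega_u)}{\theta D}=\theta\,P(\omega_u).
$$
This proves \eqref{e:atom}. By \eqref{e:same}, the same bound holds for $\Prob\{\nu_u(Z_u)>\theta\}$.

Finally, condition on all the variables other than $\xi_u$.
This determines $\nu_u$ and $Z_{u'}$, and leaves $Z_u$ distributed according to $\nu_u$. Hence
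$$
\Prob\{Z_u=Z_{u'}\mbox{ and }\nu_u(Z_u)\leq\theta\}
=\Exp\,\big[\nu_u(Z_{u'})\,\mathbf 1\{\nu_u(Z_{u'})\leq\theta\}\big]\leq\theta.
$$
Adding the two estimates proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:emb}]
It remains to show that the homomorphism is injective with positive probability.

\medskip

{\bf Scopes.}
For $v\in V^{down}_H$ and $u\in V^{up}_H$, define the sets of variables
$$
\Lambda(v):=\{X_s:\,s\in J_v\}\cup\{\xi_v\},\qquad
\Lambda(u):=\{\xi_u\}\cup\bigcup_{v\in\neigh_H(u)}\Lambda(v).
$$
The image of any vertex $w$ of $H$ is a function of the variables in $\Lambda(w)$, and
$$
|\Lambda(w)|\leq\Delta(d+1)+1\leq K.
$$
An index $s$ lies in $J_v$ for at most $M\Delta$ vertices $v$, so $X_s$ belongs to at most
$M\Delta+M\Delta^2$ of the sets $\Lambda(w)$. A variable $\xi_w$ belongs to at most $\Delta+1$ of them.
Thus every variable lies in at most $K$ sets $\Lambda(w)$, and each of these sets meets at most $K^2$ of them.

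\medskip

{\bf Bad events.} We consider the following events, indexed by single vertices or unordered pairs of distinct vertices.
\begin{itemize}
\item For $v\in V^{down}_H$, the event $\Event_v$ that $X_{J_v}$ is not $q$--stable.
Its probability is at most $1/D$.
\item For $v,v'\in V^{down}_H$, the event $\Event_{v,v'}$ that $X_{J_v}$ and $X_{J_{v'}}$
are $q$--stable and $Y_v=Y_{v'}$. Conditioning on all variables except $\xi_v$, we see that its probability is at most
$(q^d|V^{down}_{G'}|)^{-1}\leq1/(Dm)$.
\item For $u,u'\in V^{up}_H$, the event $\Event_{u,u'}$ that $Z_u=Z_{u'}$.
If $\Lambda(u)\cap\Lambda(u')=\emptyset$, then $Z_u$ and $Z_{u'}$ are independent and uniform on $A$,
so its probability is $1/|A|\leq 1/(Dm)$. Otherwise we use Lemma~\ref{l:resample}.
\end{itemize}
If none of these events occurs, the homomorphism is an embedding.
As the scope of an event we take the union of the sets $\Lambda(w)$ over its one or two indices $w$.
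Each scope has at most $2K$ variables.

\medskip

{\bf Applying the local lemma.}
The events having a given lower vertex among their indices have total probability at most $2/D$.
For a given upper vertex, the total is at most
$$
\frac1D+K^2\Big(\frac\Delta D+\frac2{\sqrt D}\Big)\leq K^{-16}+K^{-13}+2K^{-6}.
$$
Since $K\geq3$, both totals are at most $1/(8K^2)$.
A variable lies in at most $K$ sets $\Lambda(w)$, so the events having it in their scope have total
probability at most $1/(8K)$. Lemma~\ref{l:lll} with $k=2K$ completes the proof.
\end{proof}

\section{Proof of the main result}\label{s:main}

Lemma~\ref{l:drc} and Proposition~\ref{p:emb} combine into a density theorem for every graph that has a
$(d,M)$--partition.

\begin{prop}\label{p:dens}
Let $H,\Delta,m,d,M$ and $D$ be as in Proposition~\ref{p:emb}. Let $p,\eta\in(0,1]$, and put
$$
\alpha:=pe^{-\eta},\qquad q:=pe^{-2\eta},\qquad t:=\Big\lceil\frac{\log(4dD)}{\eta}\Big\rceil.
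$$
Then $H$ is contained in every bipartite graph $G$ of density at least $p$ with
\begin{equation}\label{e:final}
|V^{up}_G|\geq 2D\,\alpha^{-t}\max(m,q^{-\Delta}),\qquad
|V^{down}_G|\geq\frac{2D}{p\eta}\,m\,q^{-d}.
\end{equation}
\end{prop}
\begin{proof}
Obtain $G'$ from $G$ by deleting the lower vertices of degree less than $\alpha|V^{up}_G|$.
Counting edges gives $p\,|V^{down}_G|\leq|V^{down}_{G'}|+\alpha|V^{down}_G|$, whence
$$
|V^{down}_{G'}|\geq p(1-e^{-\eta})\,|V^{down}_G|\geq\frac{p\eta}{2}\,|V^{down}_G|\geq D\,m\,q^{-d}.
$$
Let $A$ be the set provided by Lemma~\ref{l:drc} for $G'$.
Some lower vertex is adjacent to all of $A$, and $|A|\geq D\max(m,q^{-\Delta})$.
The proportion of tuples in $A^d$ that are not $q$--stable is at most $4d\,e^{-\eta t}\leq1/D$.
Now apply Proposition~\ref{p:emb}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain}]
All $o(\cdot)$ terms below refer to $n\to\infty$ and do not depend on $p$.
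Recall that $\ell=(n\log n)^{2/3}$, and let $r:=\lceil(n\log n)^{1/3}\rceil$.
For large $n$ we have $r\leq\sqrt n/4$. Since $n\log n/r\leq\ell$,
Lemma~\ref{l:cells} gives a $(d,M)$--partition of $Q_n$ with $d\leq13\ell$ and $M=n^r$.
We apply Proposition~\ref{p:dens} with
$$
H:=Q_n,\qquad\Delta:=n,\qquad m:=2^{n-1},\qquad\eta:=\ell/n=o(1).
$$
By \eqref{e:D},
$$
\log D=(16+o(1))\,r\log n=o(\ell),\qquad
t=(16+o(1))\,\frac{rn\log n}{\ell}=(16+o(1))\,\ell.
$$
As $p\leq1/2$, we have $m\leq q^{-n}$ and $e^2\leq p^{-3}$, and any factor $e^{o(\ell)}$ is at most $p^{-o(\ell)}$.
The two right-hand sides in \eqref{e:final} are therefore
$$
2D\,e^{\eta t}\,e^{2\ell}\,p^{-n-t}\leq p^{-n-(19+o(1))\ell}
\qquad\mbox{and}\qquad
2^n\,\frac D\eta\,e^{2\eta d}\,p^{-d-1}\leq2^n\,p^{-(13+o(1))\ell}.
$$
For large $n$ the assumptions of the theorem thus imply \eqref{e:final}, and $G$ contains $Q_n$.
\end{proof}

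\begin{Remark}[Densities above one half]
For fixed $p>1/2$ the error term is smaller. Take $\eta:=\frac12\log(2p)$, so that $q=1/2$,
and take $r:=\lfloor\sqrt n/4\rfloor$. Then $d$, $\log D$ and $t$ are all $O_p(\sqrt n\log n)$.
By Proposition~\ref{p:dens}, parts of size $2^{n+O_p(\sqrt n\log n)}$ suffice.
\end{Remark}

\begin{Remark}[Small densities]
Fix $p\leq1/2$, let $n$ be large, and let $a,b\geq2^{n-1}$ be integers with $ab\leq p^{-n}/12$.
Consider the random bipartite graph with parts of sizes $a,b$ and edge probability $p(1+1/n)$.
By Chebyshev's inequality it has density at least $p$ with probability $1-o(1)$.
The expected number of embeddings of $Q_n$ into it is at most $2(e\,p^nab)^{2^{n-1}}=o(1)$.
Hence the product of the two sizes in Theorem~\ref{thmain} cannot be reduced by more than a factor $2^{n+o(n)}$.
For parts of equal size and $p<1/2$, there remains a gap between the lower bound $\max(2,p^{-1/2})^{n-o(n)}$
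and our upper bound $p^{-n-o(n)}$.
\end{Remark}

\begin{Remark}[The linear bound]\label{r:open}
We leave open whether parts of size $O(2^n)$ suffice at density $1/2$.
This would imply the theorem of \cite{OAI}, and it cannot follow from Proposition~\ref{p:dens} by a better choice of cells.
Indeed, by double counting, every $(d,M)$--partition of $Q_n$ has a cell $c$ with at most $d|c|$ neighbors.
This cell and its neighbors span $n|c|$ edges, while any $j$ vertices of the cube span at most
$\frac12j\log_2j$ edges. It follows that
$$
(d+1)\log_2\big((d+1)M\big)\geq2n.
$$
So at $p=1/2$ the second condition in \eqref{e:final} always requires $2^{n+\Omega(\sqrt n)}$ vertices.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{AS}
N.~Alon and J.~H.~Spencer, {\it The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{AHT}
D.~J.~Altschuler, H.~Huang and K.~Tikhomirov, Locally seeded embeddings, and Ramsey numbers of bipartite graphs
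with sublinear bandwidth, arXiv:2410.18223.

\bibitem{Beck}
J.~Beck, An upper bound for diagonal Ramsey numbers, Studia Sci. Math. Hungar. {\bf 18} (1983), 401--406.

\bibitem{BE}
S.~A.~Burr and P.~Erd\H os, On the magnitude of generalized Ramsey numbers for graphs,
in {\it Infinite and finite sets}, Vol.~I, Colloq. Math. Soc. J\'anos Bolyai {\bf 10}, North-Holland, 1975, 215--240.

\bibitem{CFS}
D.~Conlon, J.~Fox and B.~Sudakov, Short proofs of some extremal results II,
J. Combin. Theory Ser. B {\bf 121} (2016), 173--196.

\bibitem{FS1}
J.~Fox and B.~Sudakov, Density theorems for bipartite graphs and related Ramsey-type results,
Combinatorica {\bf 29} (2009), 153--196.

\bibitem{FS2}
J.~Fox and B.~Sudakov, Dependent random choice, Random Structures Algorithms {\bf 38} (2011), 68--99.

\bibitem{GRR}
R.~L.~Graham, V.~R\"odl and A.~Ruci\'nski, On bipartite graphs with linear Ramsey numbers,
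Combinatorica {\bf 21} (2001), 199--209.

\bibitem{Lee}
C.~Lee, Ramsey numbers of degenerate graphs, Ann. of Math. (2) {\bf 185} (2017), 791--829.

\bibitem{OAI}
OpenAI, The hypercube Ramsey number has linear order, preprint, September 23, 2026,
\url{https://github.com/openai/math}.

\bibitem{Shi1}
L.~Shi, Cube Ramsey numbers are polynomial, Random Structures Algorithms {\bf 19} (2001), 99--101.

\bibitem{Shi2}
L.~Shi, The tail is cut for Ramsey numbers of cubes, Discrete Math. {\bf 307} (2007), 290--292.

\bibitem{T}
K.~Tikhomirov, A remark on the Ramsey number of the hypercube, European J. Combin. {\bf 120} (2024), 103954;
arXiv:2208.14568.

\end{thebibliography}

\end{document}
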